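# Skein algebras of surfaces are Grothendieck rings of tensor categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every compact connected oriented surface other than the closed torus, we construct a rigid abelian monoidal category over ℚ whose Grothendieck ring is the Kauffman bracket skein algebra. Its simple objects are, up to grading shift, the elements of Thurston's band basis. This answers D. Thurston's categorification question in every genus, including closed surfaces.

## 1. Introduction

Let Σ be a compact connected oriented surface, possibly with boundary. The skein algebra $\mathrm{Sk}(\Sigma)$ is spanned over $\mathbb Z[A^{\pm1}]$ by link diagrams on Σ. A crossing equals $A\,T_0+A^{-1}T_1$, where $T_0,T_1$ are its two smoothings, and a trivial circle equals $-A^2-A^{-2}$. The product is superposition.

A *multicurve* is an embedded closed 1-manifold with no contractible component. Isotopy classes of multicurves form a basis [P]. If $L$ consists of $n_\alpha$ parallel copies of pairwise non-isotopic curves $\alpha$, put
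$$B(L)=\prod_\alpha S_{n_\alpha}(\alpha),\qquad S_0=1,\quad S_1=z,\quad S_{n+1}=zS_n-S_{n-1}.$$
These elements form the *band basis*. Thurston [T] asked for a categorification of the skein algebra in which the product becomes a monoidal product and sums become direct sums or composition series.

**Theorem 1.1.** *Suppose Σ is not the closed torus. There is a ℚ-linear abelian monoidal category $\mathcal A(\Sigma)$, with a grading shift $\langle1\rangle$, such that:*

1. *Objects have finite length, Hom spaces are finite-dimensional, the product is exact in each variable, and every object has left and right duals.*
2. *$K_0(\mathcal A(\Sigma))\cong\mathrm{Sk}(\Sigma)$ as $\mathbb Z[A^{\pm1}]$-algebras, with $A$ acting by $\langle1\rangle$.*
3. *The simple objects $b(L)\langle j\rangle$ are indexed by multicurves $L$ and integers $j$. Their classes are $A^jB(L)$.*
4. *Up to monoidal equivalence, $\mathcal A(\Sigma)$ does not depend on the handle decomposition used to construct it. Every orientation-preserving diffeomorphism $\phi$ lifts to a monoidal autoequivalence sending $b(L)$ to $b(\phi L)$.*

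### Previous results

The best previous answer is due to Allegretti, Kim and Shan [AKS]. For **genus zero** surfaces with boundary, they identify the complexified relative skein algebra with a quantized Coulomb branch. Together with [CW], this gives an abelian monoidal categorification. They leave open both positive genus and the relation between simple objects and Thurston's bases.

Queffelec and Wedrich [QW] categorified the underlying module of the $\mathfrak{gl}_2$ skein algebra and conjectured that their category is monoidal. Queffelec [Q] proved positivity of the band basis without constructing a monoidal structure. Hogancamp, Rose and Wedrich [HRW] constructed derived categorifications of skein modules for surfaces with boundary, leaving the product for future work. Recently, Qin and Shen [QS] identified the band basis of an unpunctured marked surface with the common triangular basis, and Huang and Wang [HW] categorified reduced stated skein algebras of polygons.

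Theorem 1.1 treats all genera, works integrally, and identifies the simple objects. It recovers Queffelec's positivity theorem, with the structure constants realized as Jordan–Hölder multiplicities. We do not claim an equivalence with the categories of [AKS], nor the conjecture of [QW] in its original underived form.

### Method

We glue a version of Bar-Natan's category [BN] by bar complexes, following [HRW] for 0- and 1-handles. The new ingredients are:

- a choice of signs for which stacking satisfies a canonical Künneth formula (§§2–3);
- an extension to 2-handles and a coherent product (§§4–5);
- a vanishing theorem for Ext groups in nonpositive degrees (§§6–7).

Controlling signs through Lee's deformation [L] goes back to [Bl, ETW]. Deducing coherence from discreteness of local mapping spaces is an idea used in [LMRSW]. Our t-structure is a derived counterpart of the linear complexes of [QW, Q].

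### The sphere and the torus

The sphere has the same skein algebra as the disc, and we use the category of the disc. From now on Σ is not the sphere.

On the closed torus the band basis is not positive, so it cannot be a basis of simple objects. There is, however, an elementary categorification over $\mathbb F_2$. Let $H=\mathbb Z\times\mathbb Z^2$ with product $(a,u)(b,v)=(a+b+\det(u,v),u+v)$, and let $\mathbb Z/2$ act by $u\mapsto-u$. Finite-dimensional $\mathbb Z/2$-equivariant $H$-graded $\mathbb F_2$-vector spaces have one simple object per orbit. Their Grothendieck ring is therefore $\mathbb Z[H]^{\mathbb Z/2}$, which is the skein algebra of the torus by [FG].

### Conventions

Put $k=\mathbb Q$. Complexes are bigraded by *degree* $p$ and *weight* $w$. Differentials have bidegree $(1,0)$, and **the Koszul sign rule uses the parity $p+w$**. The *height* is $p-w/2$. The shift $\langle j\rangle$ is tensor product with $k$ in bidegree $(0,j)$.

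In a dg category, $\mathrm{Ext}^p$ is the degree $p$ cohomology of the Hom complex, summed over all weights. Morphisms in derived categories have bidegree $(0,0)$. A dg functor is a *Morita equivalence* if it is a quasi-isomorphism on Hom complexes and its image generates the derived category.

## 2. A signed Bar-Natan category

For a finite set $P$, let $C_P$ be the superalgebra with odd generators $\psi_p$, $p\in P$, in which distinct generators anticommute and $\psi_p^4=1$. The elements $x_p=\psi_p^2$ are central. Grade $C_P$ modulo 4 by $\deg\psi_p=-1$.

To an arc with ends $p,q$, assign the $C_{\{p,q\}}$-module generated by a degree zero vector $u$ with $\psi_pu=\psi_qu$. It has basis $\psi_p^ju$, $0\le j\le3$, and $x_p=-x_q$ on it. Disjoint union is tensor product. Gluing two ends $p,q$ replaces a module $M$ by $M/(\psi_p-\psi_q)M$.

Gluing two arcs gives the module of an arc, via $u\otimes u\mapsto u$. Thus every abstract compact 1-manifold $T$ has a $C_{\partial T}$-module $M_T$, functorial for homeomorphisms and compatible with gluing.

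A directed point of $T$ gives an operator $x$ with $x^2=1$, which changes sign with the direction. The joint eigenspaces $M_{T,o}$ are indexed by the orientations $o$ of $T$. A circle gives a purely odd space
$$V=k\psi\oplus k\,x\psi .$$
A homeomorphism of the circle fixes $\psi$, and multiplies $x\psi$ by $-1$ exactly when it reverses orientation.

If $\partial T=\partial T'=P$, put $\mathbb H(T,T')=\mathrm{Hom}_{C_P}(M_T,M_{T'})$. Each $M_{T,o}$ is a simple module over a split Clifford algebra with an even number of generators. Hence $\mathbb H(T,T')$ is a sum of lines, one for each orientation of the closed manifold $T\cup_PT'$. Each line is spanned by an isomorphism between the corresponding eigenspaces.

We also have $\mathbb H(T,T')=\bigotimes_c\mathbb H_c$, over the circles $c$ of $T\cup_PT'$. Each $\mathbb H_c$ is free of rank one over $k[x]/(x^2-1)$.

If $c$ contains $2n_c$ points of $P$, then $\mathbb H_c$ has parity $n_c-1$. This is clear for $n_c\le1$. For the pairings $(12)(34)$ and $(14)(23)$, the formula $u\mapsto(\psi_1-\psi_2)u'$ defines an odd isomorphism on each eigenspace with $x_1=-x_2=x_3=-x_4$. The general case follows by composing $n_c-1$ such maps.

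Therefore $\mathbb H_c$ has a homogeneous basis of degrees $n_c-1$ and $n_c+1$ modulo 4. Assign these *integers* as the degrees. A *monomial* is a tensor product of such basis vectors. Picture it as a disc bounding each $c$, with a dot when the larger degree is used.

**Lemma 2.1.** *Let $f$ be obtained from monomials by composition and gluing. Let $F$ be the resulting dotted surface and $d$ the sum of their degrees. Then $f$ is a combination of monomials of degrees $d,d-4,\dots$, and is determined by $F$ up to a nonzero scalar. Its degree $d$ part is nonzero exactly when every component of $F$ is orientable, has genus plus number of dots at most one, and is not an undotted sphere.*

*Proof.* Additivity of Euler characteristic gives $d=|P|/2-\chi(F)+2\#\text{dots}$. The map $f$ is homogeneous modulo 4, and is a sum of isomorphisms of eigenspaces indexed by the orientations of $F$. It factors as a tensor product over components. We may therefore assume $F$ connected and orientable. Let $r$ be its genus plus its number of dots.

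Suppose $F$ has $s\ge1$ boundary circles. Direct their operators $x_i$ using an orientation of $F$. The maps supported on the two orientations of $F$ are spanned by
$$\Big(\prod_i(1+x_i)\pm\prod_i(1-x_i)\Big)g,$$
where $g$ is the undotted monomial. These two elements are homogeneous modulo 4, with top degrees $|P|/2+s-2$ and $|P|/2+s$ in some order. Since $d=|P|/2+s-2+2r$, the claims follow.

If $F$ is closed, $f$ is a sum of two nonzero scalars, and adding a dot replaces the sum by the difference. Whichever of these has degree $2$ modulo 4 vanishes, so the other does not. Thus $f\ne0$ exactly when $r$ is odd. Since $d=2r-2$, the claims again follow. ∎

Homogenize composition and gluing using a variable $t$ of degree 4. This gives graded categories $\mathcal B_t$, free over $k[t]$, which specialize to $\mathbb H$ at $t=1$. Put $\mathcal B=\mathcal B_t/(t)$. Give a morphism of degree $d$ weight $2d$, so that all morphisms have height zero.

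A *matching* is a crossingless tangle in a disc without closed components. We have:

- **(B1)** Between matchings, $\mathcal B$ is nonnegatively graded. Degree zero is spanned by identities, and degree one by saddles.
- **(B2)** $T\sqcup\bigcirc\cong T\otimes V$, where $V$ has bidegrees $\pm(1,2)$.
- **(B3)** A crossingless tangle $m$ in a rectangle has left and right adjoints, given up to shift by its reflection.

For (B3), use folded copies of $m\times[0,1]$ as unit and counit. Lemma 2.1 gives the zigzag identities after rescaling.

## 3. Crossings and layers

Let $\sigma$ be the line of degree one maps $T_0\to T_1$ between the smoothings of a crossing. Define
$$[\![\times]\!]=\mathrm{Cone}(\sigma\otimes T_0\to T_1)\langle-1\rangle .$$
Its terms are $\ell_0\otimes T_0$ and $\ell_1\otimes T_1$, where $\ell_0,\ell_1$ are odd lines of bidegrees $(0,1)$ and $(0,-1)$. Gluing defines a complex $[\![D]\!]$ for every tangle diagram. No ordering of the crossings is needed.

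At $t=1$, decompose $[\![\times]\!]$ according to the directions at its four ends. The two alternating patterns give cones of isomorphisms. The other four patterns are the orientations of the abstract 1-manifold $X$ underlying the crossing. Each occurs in exactly one smoothing, whose eigenspace is oddly isomorphic to that of $M_X$. Since the $\ell_i$ are odd, there is an even homotopy equivalence
$$\Phi:[\![\times]\!]|_{t=1}\longrightarrow M_X .$$
The half-turn of the crossing permutes these four patterns freely. We fix $\Phi$ equivariant under it, so that $\Phi$ can be applied unambiguously at any crossing.

**Lemma 3.1.** *Let $R$ be the two-crossing side of a Reidemeister II move, and $I$ the crossingless side. There is a homotopy equivalence $\rho:I\to[\![R]\!]$ over $\mathcal B_t$, of bidegree zero, with $\Phi\rho=\mathrm{id}$ at $t=1$.*

*Proof.* The complex has the shape $e\to I\oplus(e\otimes V)\to e$, where $e$ is the cup-cap tangle. By Lemma 2.1, the component into $e\otimes x\psi$ and the component out of $e\otimes\psi$ are invertible. Cancelling them gives $\rho$. At $t=1$, the composite $r=\Phi\rho$ is a unit of $k[x_1,x_2]/(x_1^2-1,x_2^2-1)$. It suffices to show that $r$ is a scalar.

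Close up the two strands. On the sphere, the resulting diagram consists of two perpendicular great circles $c_1,c_2$, one lying over the other. Let $g_i$ be the half-turn about the axis perpendicular to $c_i$. It exchanges the crossings, preserves the orientation of $c_i$, and reverses that of the other circle. It acts on the complex and commutes with $\Phi$.

Two of the four resolutions have two circles, and $g_i$ exchanges them. The other two have one circle. The degree $-2$ part of the complex is spanned by the undotted generators of the first two resolutions. Their differentials are nonzero multiples of the undotted generator of the $T_1T_1$ resolution. We can therefore write the cycle $\rho(\psi\otimes\psi)$ as $z_1+z_2$, with one term in each of the first two resolutions and
$$dz_1=-dz_2=y\ne0,\qquad y\in\ell_1\otimes\ell_1\otimes k\psi .$$
Now $g_i$ fixes $\psi$ and exchanges two odd lines, so $g_iy=-y$. It follows that $g_i$ exchanges $z_1$ and $z_2$.

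Thus $r(\psi\otimes\psi)$ is invariant under both $g_i$. These fix $\psi\otimes\psi$ and change the signs of $x_1$ and $x_2$ separately. Hence $r$ is a scalar. ∎

An *$n$-layer diagram* in a disc is a transverse superposition $D=(D_1,\dots,D_n)$ of tangle diagrams, with $D_i$ over $D_j$ for $i<j$. Crossings between different layers are *mixed*. The others are *internal*.

**Proposition 3.2 (Künneth formula).** *Suppose $D,D'$ have crossingless layers and the same boundary, layer by layer. Over $\mathcal B$, there is an isomorphism of bigraded spaces*
$$\kappa:H^*\mathrm{Hom}([\![D]\!],[\![D']\!])\xrightarrow{\ \sim\ }\bigotimes_i\mathcal B(D_i,D_i').$$
*In particular, this cohomology has height zero. The maps $\kappa$ respect isotopies, composition and gluing. Separating the layers in several stages gives the same map.*

*Proof.* We prove the following statement over $\mathcal B_t$: there is a bigraded $k[t]$-linear isomorphism $\kappa$ which specializes at $t=1$ to conjugation by $\Phi$ at all mixed crossings.

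A homogeneous element of a free graded $k[t]$-module is determined by its degree and its value at $t=1$. Thus $\kappa$ is unique, and inherits all the compatibilities from $\Phi$. The complexes and their cohomology are free over $k[t]$, so we may then set $t=0$.

Let $n=2$. By Lemma 3.1, the statement is invariant under Reidemeister II moves between the layers of $D$ or of $D'$. It is also invariant under attaching the same mixed crossing to the boundaries of both diagrams. Indeed, this operation is invertible up to homotopy and commutes with conjugation by $\Phi$.

Attach crossings until the endpoints of the two layers occupy disjoint boundary intervals. Then isotope the layers into disjoint half-discs. Since each layer is crossingless, only Reidemeister II moves occur. For disjoint layers the statement is immediate.

For $n>2$, treat the first $n-1$ layers as one. Apply the two-layer result to every pair of resolutions of its internal crossings. Compatibility with composition and gluing shows that these isomorphisms commute with the remaining differential. Now use induction. ∎

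## 4. The dg category of a surface

### Local theories

A *theory* assigns a dg category of diagrams to each oriented polygon with boundary conditions on its sides. It also assigns a gluing dg functor to each decomposition of a disc into polygons. We use only the following examples.

- The theory $\mathcal K_n$ has $n$-layer diagrams as objects, and Hom complexes $\mathrm{Hom}([\![D]\!],[\![D']\!])$. A boundary condition on a side is the word recording the layers of its endpoints. Put $\mathcal K=\mathcal K_1$.
- A tensor product of theories has tuples of diagrams as objects, with no record of their relative position.
- A subtheory must be closed under gluing and contain the product diagrams and isotopies. An example is $\mathcal B\subset\mathcal K$.

Morphisms of theories preserve gluing, product diagrams and isotopies.

Identify two isotopies if they induce the same bijection of directed edges and circles. Isotopies then form a groupoid with finite automorphism groups. **Every direct sum over diagrams below is taken modulo this groupoid, by coinvariants.** This absorbs the canonical isotopies expressing associativity of gluing. In characteristic zero, bar complexes formed in this way still compute derived tensor products.

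### Derived gluing

Let a dg bicategory $\mathbf M$ act on the left on dg categories $\mathcal X(p)$, and on the right on dg categories $\mathcal Y(p)$. Define $\mathcal Y\odot_{\mathbf M}\mathcal X$ to have objects $(Y,X)\in\mathcal Y(p)\times\mathcal X(p)$. Its morphisms to $(Y',X')\in\mathcal Y(p')\times\mathcal X(p')$ form the simplicial bar construction with $j$-simplices
$$\bigoplus_{m_0,\dots,m_j:\,p\to p'}\mathcal Y(Y,Y'm_0)\otimes\mathbf M(m_0,m_1)\otimes\cdots\otimes\mathbf M(m_{j-1},m_j)\otimes\mathcal X(m_jX,X').\tag{4.1}$$
We call the $m_i$ *walls*. Two $j$-simplices compose by composing their walls to $m_i'm_i$, composing the middle factors horizontally, and composing the end factors.

This is a simplicial dg category with constant objects. If the input is already simplicial, we apply the construction levelwise and take the diagonal.

When the pieces are diagrams which fill a disc $E$, composing
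$$YX\to Y'm_0X\to\cdots\to Y'm_jX\to Y'X'$$
defines an *evaluation functor* to the category of $E$. It is compatible with further gluing.

### Surfaces

Fix a theory $\mathcal P$ and a handle decomposition of Σ. Let $\Sigma^\circ$ be the union of the 0- and 1-handles. Call the attaching intervals of the 1-handles *seams*.

Apply (4.1) with $\mathcal Y$ the tensor product of the categories of the 0-handles, and $\mathcal X$ that of the 1-handles. For $\mathbf M$ take the tensor product, over the seams, of the bicategories of diagrams in a rectangle. This defines $\int_{\Sigma^\circ}\mathcal P$, for any boundary condition on $\partial\Sigma^\circ$.

For a 2-handle $D_v$, a collar $A_v$ of its attaching circle inherits a decomposition into alternating 0- and 1-handles. Gluing collars, handle by handle and wall by wall, makes the categories $\int_{A_v}\mathcal P$ into a bicategory $\mathbf A_v$. It acts on $\int_{\Sigma^\circ}\mathcal P$ in the same way. It acts on $\mathcal P(D_v)$ by evaluation. Put
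$$\int_\Sigma\mathcal P=\Big(\int_{\Sigma^\circ}\mathcal P\Big)\odot_{\bigotimes_v\mathbf A_v}\bigotimes_v\mathcal P(D_v).$$

Finally take normalized chains, with composition given by the Eilenberg–Zilber shuffle map. We obtain a dg category whose objects are diagrams transverse to the handle decomposition. By the Eilenberg–Zilber theorem, each use of (4.1) computes a derived tensor product.

Unless stated otherwise, diagrams have no endpoints on $\partial\Sigma$. Write $\mathsf D(\mathcal P)$ for the derived category of $\int_\Sigma\mathcal P$. The construction is functorial in $\mathcal P$. Shuffle maps give natural associative external products
$$\boxtimes:\mathsf D(\mathcal P)\times\mathsf D(\mathcal Q)\to\mathsf D(\mathcal P\otimes\mathcal Q).$$
Since $\mathcal B$ is defined for abstract 1-manifolds, evaluation also gives a functor $\Omega$ from $\int_\Sigma\mathcal B$ to bigraded spaces, with $\Omega(L)=V^{\otimes\pi_0(L)}$.

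**Lemma 4.1.** *Suppose $\mathcal P\to\mathcal Q$ is surjective on boundary conditions, and is a Morita equivalence on each polygon with fixed boundary conditions. Then $\int_\Sigma\mathcal P\to\int_\Sigma\mathcal Q$ is a Morita equivalence.*

*Proof.* Derived tensor products are Morita invariant, so the maps on (4.1) are quasi-isomorphisms. Every object comes from the tensor product of the categories of the handles, for some boundary conditions on their sides. Lifting those conditions shows that the image generates. Apply this first to $\Sigma^\circ$ and the collars, and then to Σ. ∎

In particular, $\mathsf D(\mathcal B)\simeq\mathsf D(\mathcal K)$, by the cube of resolutions.

**Lemma 4.2.** *Crossingless diagrams which are isotopic relative to the boundary are isomorphic in the homotopy category of $\int_\Sigma\mathcal B$.*

*Proof.* Suppose a wall $m$ has an adjoint $m^*$ in the homotopy bicategory, with unit $\eta:1\to mm^*$ and counit $\epsilon:m^*m\to1$. Identity morphisms with wall $m$ give a map $(Ym,X)\to(Y,mX)$. The element $Y\eta\otimes\epsilon X$, with wall $m^*$, gives a map back. The bar differential allows $\eta$ or $\epsilon$ to pass across the tensor sign. The zigzag identity then shows that the maps are inverse. Thus $m$ can be pushed across the cut.

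By (B3), this applies at every seam. An isotopy of $\Sigma^\circ$ is a composite of isotopies supported in slightly enlarged handles. This proves the lemma for $\Sigma^\circ$ and for the collars.

Consequently, every crossingless diagram in a collar is isomorphic to a composite of invertible rotations and of cups and caps lying in single handles. It therefore has an adjoint. The same argument now applies to the 2-handles. ∎

**Lemma 4.3.** *Different handle decompositions give equivalent categories $\mathsf D(\mathcal K)$. The equivalences preserve isotopy classes of multicurves. They are zigzags of functors which are natural in $\mathcal P$ and commute with $\boxtimes$.*

*Proof.* Consider two moves, each replacing a disc $E$ by a single 0-handle:

(I) $E$ consists of two 0-handles and a 1-handle joining them.

(II) $E$ consists of a 0-handle, a 1-handle attached to it, and a 2-handle running once over this 1-handle and over no other.

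Any two ribbon graph spines of a surface are related by contractions and expansions of non-loop edges. This is dual to the connectivity of arc systems [Ha]. These are the moves (I).

If $\Sigma^\circ$ has at least two boundary circles, we can choose a spine for which a prescribed 2-handle is removable by (II). We can thus reduce to no 2-handles, or to one if Σ is closed. So the two moves and isotopy connect all decompositions.

Evaluation on $E$, and on the corresponding parts of the remaining collars, gives functors with the stated naturality. It suffices to show that they are quasi-isomorphisms on Hom complexes for $\mathcal B$.

For (I), the functor $m\mapsto\mathcal B(Y,Y'm)$ is corepresentable by (B3). The Yoneda lemma identifies (4.1) with the Hom space of the glued disc. The same applies in the collars.

For (II), the remaining collars change by (I). By Lemma 4.2, we may test on diagrams avoiding the 2-handles. It then suffices to consider tangles $T,T'$ in $E$ ending on the remaining seams. We may isotope these into its 0-handle. If $A$ is the collar of the cancelled 2-handle, their Hom complex is
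$$\mathcal B(T,T')\otimes\Big(\mathrm{Hom}_A(\emptyset,-)\otimes^{\mathbf L}_{\int_A\mathcal B}\mathcal B(-,\emptyset)\Big).$$
By the Yoneda lemma, evaluation identifies this with $\mathcal B(T,T')$. ∎

## 5. The monoidal structure

**Proposition 5.1.** *$\mathsf D(\mathcal K)$ has a monoidal product $*$, with unit $\emptyset$, which sends transverse diagrams to their superposition. It is exact and preserves sums and shifts in each variable. The equivalences of Lemma 4.3 are monoidal.*

*Proof.* A *model of arity $n$* is a subtheory $\mathcal U\subset\mathcal K_n$ containing all objects, together with a morphism $\kappa_{\mathcal U}:\mathcal U\to\mathcal K^{\otimes n}$ sending a diagram to its layers. We require that:

- the inclusion is a quasi-isomorphism on Hom complexes;
- $\kappa_{\mathcal U}$ is a surjective quasi-isomorphism on Hom complexes;
- for crossingless layers, $\kappa_{\mathcal U}$ induces $\kappa$ on cohomology.

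By Lemma 4.1, a model defines a functor
$$m_{\mathcal U}:\mathsf D(\mathcal K)^n\xrightarrow{\boxtimes}\mathsf D(\mathcal K^{\otimes n})\xleftarrow{\ \sim\ }\mathsf D(\mathcal U)\longrightarrow\mathsf D(\mathcal K).$$
The last arrow forgets the division into layers. An inclusion of models, compatible with their maps to $\mathcal K^{\otimes n}$, induces an isomorphism of these functors.

*Models exist.* A Hom complex of $\mathcal K_n$ is a double complex, with differentials from the mixed and the internal crossings. The mixed crossings contribute an integer to the height, which we call the *mixed height*. Define $\mathcal U_n$ by canonical truncation in the mixed direction. That is, keep all elements of negative mixed height, and the cycles for the mixed differential in mixed height zero.

This is closed under composition and gluing. Apply Proposition 3.2 to each pair of internal resolutions. It shows that projection to mixed cohomology makes $\mathcal U_n$ a model. Put $*=m_{\mathcal U_2}$.

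*Models compose.* Let $\mathcal U$ have arity $r$, and let $\mathcal V_1,\dots,\mathcal V_r$ be models. Group the layers into $r$ consecutive blocks. Define $\mathcal U(\mathcal V_1,\dots,\mathcal V_r)$ to consist of the morphisms $f$ of $\mathcal U$ with $\kappa_{\mathcal U}(f)\in\bigotimes_i\mathcal V_i$.

Surjectivity of $\kappa_{\mathcal U}$ and the last assertion of Proposition 3.2 show that this is a model. Its functor is canonically $m_{\mathcal U}(m_{\mathcal V_1},\dots,m_{\mathcal V_r})$. This identification is associative and natural in inclusions, because the corresponding diagrams of theories commute.

*The associator.* Let $\mathcal V$ be either $\mathcal U_2(\mathcal U_2,\mathcal K)$ or $\mathcal U_2(\mathcal K,\mathcal U_2)$. For the mixed differential, its Hom complexes split over pairs of internal resolutions, and have cohomology only in mixed height zero. So its truncation $\mathcal V\cap\mathcal U_3$ is a model included in both $\mathcal V$ and $\mathcal U_3$. The two bracketings are thus joined by a zigzag of inclusions. This defines the associator.

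*The pentagon.* For any model $\mathcal U$, let $\mathcal U^\flat$ be obtained by restricting to crossingless layers and canonically truncating at height zero. The map $\mathcal U^\flat\to\mathcal K^{\otimes n}$ satisfies Lemma 4.1, so it also defines a functor $m_{\mathcal U^\flat}$.

We have $\mathcal U^\flat\subset\mathcal U_n^\flat$. The two maps to $\mathcal K^{\otimes n}$ agree on $\mathcal U^\flat$, since both kill negative height and induce $\kappa$. We get isomorphisms
$$m_{\mathcal U}\cong m_{\mathcal U^\flat}\cong m_{\mathcal U_n^\flat}$$
compatible with every inclusion of models. Hence every closed zigzag of inclusions induces the identity. The five sides of the pentagon form such a zigzag in arity four.

Finally, inserting an empty layer gives two morphisms $\mathcal K\to\mathcal U_2$. They show that $\emptyset*-$ and $-*\emptyset$ are isomorphic to the identity. This suffices for the unit axiom [EGNO, Definition 2.1.1]. The remaining assertions follow from the construction and the naturality in Lemma 4.3. ∎

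## 6. Vanishing for surfaces with boundary

Let $\mathcal T(\Sigma)$ be the category of compact objects in $\mathsf D(\mathcal K)$. By Lemma 4.2 and (B2), it is generated, as a thick subcategory, by the shifts of multicurves.

**Theorem 6.1.** *Suppose $\partial\Sigma\ne\emptyset$ or $\chi(\Sigma)<0$. There are objects $b(L)\in\mathcal T(\Sigma)$, indexed by multicurves, such that:*

(a) *$\mathrm{Ext}^{<0}(b(L),b(L'))=0$. The space $\mathrm{Ext}^0(b(L),b(L'))$ is one-dimensional if $L=L'$, and zero otherwise.*

(b) *Each multicurve $L$ is a direct sum of objects $b(L')$, with multiplicities given by its expansion in the band basis.*

In this section assume $\partial\Sigma\ne\emptyset$, and use a decomposition without 2-handles.

### A nonnegatively graded complex

Isotope $L$ and $L'$ separately to meet the seams minimally. The seams cut them into *segments*, none of which has both ends on the same seam.

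By (B1) and (B2), the reduced bar complex computes $\mathrm{Hom}(L,L')$. A basis element has, on each seam, a chain of positive degree monomials $m_0\to\cdots\to m_j$. The $m_i$ are matchings of the points of $L\sqcup L'$ on that seam. In each handle, the segments and the adjacent end matchings form circles, and the basis element includes a monomial for these circles.

If a circle $c$ contains $s_c$ segments, the degree of the basis element is
$$\sum_{\text{arrows }f}(\deg f-1)+\sum_c\Big(\frac{s_c}2-1\Big)+2\#\{\text{dots in handles}\}.$$
Here we used that the total number of segments equals the total number of points on seams. Every $s_c\ge2$, so the complex vanishes in negative degrees.

Call the basis elements of degree zero *words*. In a word, all arrows are saddles, and all circles are undotted and have two segments.

**Lemma 6.2.** *Every degree zero cycle is a combination of words without saddles.*

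*Proof.* Fix a cycle, and call a word *present* if its coefficient is nonzero.

*Step 1: adjacent saddles.* Fix all of a word except the middle matching in two consecutive saddles $a\to b\to c$. The coefficients $\lambda_b$ of the resulting words satisfy
$$\sum_b\lambda_b\,(a\to b\to c)=0\quad\text{in }\mathcal B^2(a,c).\tag{6.1}$$
The two saddles share zero, one or two arcs of $b$. Lemma 2.1 describes the three cases.

- If they share none, $a$ and $c$ differ on two disjoint quadruples. The composite is nonzero, and the only other possible $b$ comes from exchanging the saddles.
- If they share one, $a$ and $c$ differ on six points. The composite is nonzero, and every possible $b$ agrees with $a$ elsewhere.
- If they share two, then $a=c$. The composite is a nonzero multiple of $x_i\pm x_j$, where $i,j$ are the arcs of $a$ being joined.

In particular, exchanging adjacent disjoint saddles in a present word gives a present word.

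*Step 2: pushing a saddle through a handle.* Consider a saddle at the end of a chain on a seam $e$. One term of the differential applies it to the adjacent handle. This merges two circles into a circle with four segments.

Any other word contributing the same term must split this circle by a saddle on a different seam. That requires all four segments to run from $e$ to the same seam $e'$. The other word is then obtained by moving the saddle through the handle to $e'$. Thus, in a present word, an end saddle can always be pushed through the adjacent handle, and the result is present.

*Step 3: only parallel curves interact.* Let Γ be the graph whose vertices are the handles and whose edges are the seams. The *type* of a point of $L\sqcup L'$ on a seam is the bi-infinite path in Γ followed by its component, based at that seam.

Matched points in a present word have the same type. To see this, push away the saddles between their matching and one end of the chain. The pair then belongs to a two-segment circle, so it continues to a matched pair on the next seam. Repeat indefinitely in both directions. It follows that the four points of any saddle have the same type.

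Components are primitive reduced cycles in Γ, and no such cycle equals its reverse. Points of the same type are therefore exactly the corresponding points on isotopic components.

For an isotopy class $\alpha$, let $\Lambda_\alpha$ be the set of components of $L\sqcup L'$ in that class. Order those of $L$ transversally, followed by those of $L'$ in the reverse order. Follow $\alpha$ once and restrict each matching to the relevant type. This gives a closed path of noncrossing matchings of $\Lambda_\alpha$, whose steps are the saddles belonging to $\alpha$. Pushing saddles, and exchanging saddles of different types, leave all these closed paths unchanged.

*Step 4: an extremal word.* For a matching of an ordered set put $|m|=\sum(j-i)$, summed over its pairs $i<j$. A saddle exchanges two nested arcs and two unnested arcs. The unnested matching has strictly smaller value.

Suppose some present word contains a saddle. Among such words, maximize the sum of $|m|$ over the vertices of all the nonconstant closed paths. One of these paths has a *valley* $a\to b\to c$, with $|b|<|a|,|c|$. By Steps 1 and 2, move its first saddle forward until it is adjacent to the second on one seam. This does not change the maximized sum.

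Apply (6.1) there. Any replacement of $b$ within this type which is not a valley has larger value, so its coefficient is zero. We claim that the composites through valleys are linearly independent.

For disjoint quadruples, the other order gives a peak, so the valley is unique. On six points the five matchings are
$$u=(12)(34)(56),\qquad v=(16)(23)(45),$$
$$p=(14)(23)(56),\qquad q=(12)(36)(45),\qquad r=(16)(25)(34).$$
Each of $u,v$ is adjacent to each of $p,q,r$, and there are no other saddles. The saddles point upward as $u<p,q<v<r$ and $u<r$. Thus two distinct matchings have at most one valley between them.

If $a=c$, a valley joins an arc to one immediately nested inside it. These pairs are edges of a forest, so the forms $x_i\pm x_j$ are independent. Saddles of other types involve other variables.

This proves the claim. Equation (6.1) now forces the coefficient of our word to vanish, a contradiction. ∎

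### The band objects

Words without saddles are cycles, so they form a basis of $\mathrm{Ext}^0(L,L')$. They have weight zero. Each is determined by a noncrossing matching of every $\Lambda_\alpha$. Its surface is a union of annuli joining the matched curves.

Orient the curves in each class in parallel. Under $\Omega$, an annulus gives, up to a nonzero scalar, the identity of $V$, a nondegenerate pairing on $V$, or the inverse copairing. The pairing is determined up to scalar by Lemma 2.1. Exchanging the ends of the annulus shows that it is symmetric or antisymmetric.

These maps therefore give a representation of the Temperley–Lieb category $\mathrm{TL}$ with loop value $2$ or $-2$. Over ℚ this category is semisimple, and the representation is faithful. Its simple objects are the Jones–Wenzl idempotents, whose classes are the polynomials $S_n$.

Thus $\Omega$ gives an injection, compatible with composition,
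$$\mathrm{Ext}^0(L,L')\hookrightarrow\bigotimes_\alpha\mathrm{TL}(n_\alpha,n_\alpha').$$
It is bijective when $L,L'$ are submulticurves of one multicurve, because all the matchings then occur. Define $b(L)$ as the image of the product of the Jones–Wenzl idempotents. Both assertions of Theorem 6.1 follow when $\partial\Sigma\neq\emptyset$.

## 7. Vanishing for closed surfaces

Now let Σ be closed, with $\chi(\Sigma)<0$. Put $L,L'$ in minimal position. For a component $R$ of their complement, with $c(R)$ corners, define
$$\theta(R)=\frac{c(R)}4-\chi(R).$$
Every disc region has at least four corners, so $\theta(R)\ge0$. Also $\sum_R\theta(R)=-\chi(\Sigma)>0$.

**Proposition 7.1.** *Let $D_0$ be a small open disc in a region with $\theta>0$. The functor $\iota:\mathcal T(\Sigma\setminus D_0)\to\mathcal T(\Sigma)$ is bijective on $\mathrm{Ext}^p(L,L')$ for $p\le0$.*

The functor $\iota$ comes from attaching $D_0$ as a 2-handle. Handle moves in its complement commute with $\iota$, so we may choose the decomposition freely.

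Say that a complex is $\ge a$ if its cohomology lies in degrees at least $a$. We use the following fact.

**(7.1)** *Suppose a dg category has no negative cohomology, and its identities form a basis of its degree zero cohomology. The derived tensor product of modules which are $\ge a$ and $\ge b$ is $\ge a+b$.*

Indeed, the bar spectral sequence starts from Tor over the cohomology category. In the reduced bar complex computing this Tor, each arrow has degree at least one and is shifted down by one.

### Filtering a 2-handle

Let $\mathcal R$ be the dg category of closed diagrams in its collar. Section 6 applies to it. Write $b_n$ for the band object of $n$ parallel cores. Let $\omega$ be the $\mathcal R$-module $X\mapsto\mathcal B(X,\emptyset)$, obtained by placing $X$ in the disc. This is a derived analogue of the Kirby color of [HRW2].

For $L,L'$ avoiding the 2-handles, put
$$M((X_v))=\mathrm{Hom}_{\Sigma^\circ}\Big(L,\ L'\sqcup\bigsqcup_vX_v\Big),$$
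and extend $M$ to derived categories by derived tensor product. By definition,
$$\mathrm{Hom}_\Sigma(L,L')\simeq M(\omega,\dots,\omega).$$

Let $\omega_n$ be obtained by restricting $\omega$ to $b_0,\dots,b_n$ and inducing back. Then $\omega_0=\emptyset$, and $\omega$ is the homotopy colimit of the $\omega_n$.

Let $\pi_n$ be projection to the right orthogonal of $b_0,\dots,b_{n-1}$. It is the cone of the counit for restriction to these objects followed by induction. Put $\Delta_n=\pi_nb_n$. Morita theory gives
$$\mathrm{Cone}(\omega_{n-1}\to\omega_n)=\pi_n\omega_n\simeq W_n\otimes^{\mathbf L}_{E_n}\Delta_n,$$
where
$$E_n=\mathrm{End}(\Delta_n)\simeq\mathrm{Hom}(b_n,\Delta_n),\qquad W_n\simeq\mathrm{Hom}(b_n,\pi_n\omega_n).$$

Hom complexes between distinct $b_j$ are $\ge1$. By (7.1), $E_n$ is the cone of a map from a complex $\ge2$ to $\mathrm{End}(b_n)$. So it is $\ge0$, with $H^0=k$. Since $\omega(b_j)$ is $\ge-j$, the same cone description shows that $W_n$ is $\ge-n$.

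Filter all the 2-handles in this way. By (7.1), the piece indexed by $(n_v)$ satisfies:

**(7.2)** *If $M((\Delta_{n_v}))$ is $\ge a$, that piece is $\ge a-\sum_vn_v$.*

The part with $n_v=0$ at $D_0$ is the Hom complex of $\Sigma\setminus D_0$.

### Projectors

In a rectangle with $n$ points at each end, let $P_n$ be the cone of the map to the identity tangle from its reduced bar resolution by the nonidentity matchings. This is a version of the categorified Jones–Wenzl projector [CK].

By (B1), its terms are matchings tensored with spaces in nonnegative degrees. By construction, it is right orthogonal to all nonidentity matchings. By (B3), attaching a cap or cup to it gives a contractible complex. Consequently $P_N$ absorbs any $P_n$ attached to $n$ consecutive strands at one of its ends.

The object $\Delta_n$ is isomorphic to $n$ parallel cores with $P_n$ inserted in every handle of the collar. Indeed, the nonidentity terms of this complex are generated by $b_0,\dots,b_{n-1}$. Moreover, its Hom complex from $j<n$ cores is acyclic, because every wall matching then attaches a turnback to a projector. These two properties characterize the projection $\pi_n$.

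### Proof of Proposition 7.1

Choose a cell decomposition whose 1-skeleton contains $L\cup L'$, with the crossings as four-valent vertices. Thicken it to a handle decomposition, with $D_0$ one of the 2-handles. Fix labels $n_v$ on the 2-cells. For an edge or vertex $f$, let $N_f$ be the largest label of an adjacent 2-cell.

Compute $M((\Delta_{n_v}))$ by the reduced bar complex, with the projectors inserted, and filter by bar length. The arrows on the seams contribute nonnegative degrees. Each handle contributes the complex of a closed network of projectors, with the shift $|P|/2$ from §2.

A handle complex is acyclic if an adjacent matching joins two strands of the same block of collar curves. Each seam meets two such blocks, and at most one point of $L\cup L'$. So the total complex is acyclic unless:

- the labels have a constant value $n_R$ in each region $R$;
- they differ by exactly one across each edge of $L\cup L'$.

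In that case each end matching is uniquely determined. It has $N_e$ arcs, where $e$ is the corresponding edge. Each edge has two seams, so the shifts add up to $2\sum_eN_e$.

We claim that the unshifted network in the handle $f$ is $\ge-N_f$. Absorb smaller or equal projectors into their neighbors. With one exception, this leaves a single $P_{N_f}$, closed off by a matching of its $2N_f$ ends. Each term then has at most $N_f$ circles, and each circle contributes degree at least $-1$.

The exception is a crossing with cyclic labels $(n,n+1,n,n+1)$. Here two copies of $P_{N_f}$ remain, and all $2N_f$ connecting strands run from one to the other. Every circle uses at least two connecting strands. There are again at most $N_f$ circles, which proves the claim.

By (7.2), the piece indexed by $(n_v)$ lies in degrees at least
$$-\sum_{\text{vertices }y}N_y+\sum_{\text{edges }e}N_e-\sum_{\text{2-cells }v}n_v.\tag{7.3}$$

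The open cells in a region $R$ contribute $-n_R\chi(R)$. Distribute the contribution of each edge of $L\cup L'$ equally between its ends. At a vertex of $L\cup L'$ which is not a crossing, the total is zero.

At a crossing, let $s$ be the sum of the four corner labels. The four half-edges contribute $s/2+1$. The labels are $(n,n+1,n+2,n+1)$ or $(n,n+1,n,n+1)$, so $N_y\le s/4+1$. The crossing thus contributes at least $s/4$. Therefore (7.3) is at least
$$\sum_Rn_R\,\theta(R).$$
This is positive whenever the label of $D_0$ is positive. The cone of $\mathrm{Hom}_{\Sigma\setminus D_0}(L,L')\to\mathrm{Hom}_\Sigma(L,L')$ is exhaustively filtered by these pieces. Hence it is $\ge1$. ∎

### Proof of Theorem 6.1 for closed surfaces

Given $L,L'$, choose $D_0$ as in Proposition 7.1. For a component $Q$ of $\Sigma\setminus L$ we have $\sum_{R\subset Q}\theta(R)=-\chi(Q)$. So the component containing $D_0$ has negative Euler characteristic.

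It follows that parallel components of $L$ remain parallel in $\Sigma\setminus D_0$. It also follows that Proposition 7.1 applies to any two submulticurves of $L$, after pushing them apart. The same holds for $L'$.

Define $b(L)$ by applying $\iota$ to the band object in $\Sigma\setminus D_0$. It is the unique indecomposable summand of $L$ which is not a summand of a proper submulticurve. Thus it does not depend on $D_0$. Assertions (a) and (b) follow from Proposition 7.1 and §6. ∎

## 8. Proof of Theorem 1.1

### The abelian category

We use a standard fact (see [BBD, §1.3] and [S]). Suppose a set of nonzero objects in a triangulated category has no negative Ext groups, and every morphism between its members is zero or invertible. Then the triangulated subcategory they generate has a bounded t-structure. Its heart is their extension closure, has finite length, and has these objects as its simples. The reason is that two consecutive factors of an iterated extension which are in the wrong cohomological order either split or cancel.

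By Theorem 6.1(a), this applies to the objects $b(L)\langle j\rangle$. A triangulated category with a bounded t-structure is idempotent complete [LC]. By Theorem 6.1(b), the subcategory they generate is therefore all of $\mathcal T(\Sigma)$.

Let $\mathcal A(\Sigma)$ be the heart. It contains every multicurve. Its Hom spaces are finite-dimensional, by induction on length.

### A simple curve is self-dual

Let $\gamma$ be a noncontractible simple closed curve, with consecutive parallel copies $\gamma_1,\gamma_2,\gamma_3$ in $\Sigma^\circ$. The annuli between them give morphisms
$$\eta:\emptyset\to\gamma_1*\gamma_2,\qquad\epsilon:\gamma_2*\gamma_3\to\emptyset .$$
No mixed crossings occur in $\eta*\mathrm{id}$ or $\mathrm{id}*\epsilon$, so these are computed by juxtaposition. The associator is the identity of $\gamma_1\sqcup\gamma_2\sqcup\gamma_3$, because this same diagram belongs to every model.

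The zigzag $\gamma_3\to\gamma_1$ therefore has an annulus as its surface. It is nonzero under $\Omega$, and hence is an isomorphism of simple objects. Use it to identify $\gamma_3$ with $\gamma_1$. The other zigzag is a scalar $z$ satisfying $(\mathrm{id}*z)\eta=\eta$, so $z=1$.

Thus $\gamma$ is self-dual, and $\gamma*-$ is self-adjoint.

### The product preserves the heart

Define the *level* of $b(L)\langle j\rangle$ to be the geometric intersection number of $L$ and $\gamma$. We show by induction on the level $n$ that $\gamma*b(L)\in\mathcal A(\Sigma)$. Compare the minimal counterexample argument in [Q].

If $n=0$, this object is a summand of the multicurve $\gamma\sqcup L$.

For $n>0$, put $L$ in minimal position with $\gamma$. Then $\gamma*L$ is an iterated extension of weight shifts of its $2^n$ resolutions. The two constant resolutions differ from $L$ by a fractional twist near $\gamma$. They form no bigons with $\gamma$, so they have no contractible components and lie in the heart. Every other resolution has a turnback near $\gamma$, and meets $\gamma$ in fewer than $n$ points after isotopy.

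Consequently, for $j\ne0$, all composition factors of $H^j(\gamma*b(L))$ have level less than $n$.

Suppose the top nonzero cohomology is in degree $j>0$, and let $c$ be a simple quotient of it. There is a nonzero map $\gamma*b(L)\to c[-j]$. By adjunction there is a nonzero map $b(L)\to(\gamma*c)[-j]$. This is impossible, since $\gamma*c$ is in the heart by induction.

If the bottom cohomology is in degree $j<0$, take a simple subobject $c$. Adjunction gives a nonzero map $(\gamma*c)[-j]\to b(L)$, which is equally impossible. This completes the induction.

Every multicurve is a product of its components, and $b(L)$ is a summand of $L$. So products of simple objects lie in the heart. Taking extensions shows that $\mathcal A(\Sigma)$ is closed under $*$. The product is exact there, because it preserves triangles.

### Rigidity

Let $X\in\mathcal A(\Sigma)$. By Brown representability, $-*X$ has an exact right adjoint $G$ on $\mathsf D(\mathcal K)$. Put $X^\vee=G(\emptyset)$.

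The natural map $Y*X^\vee\to G(Y)$ is invertible for dualizable $Y$, and so for multicurves and their shifts. It is therefore invertible on the thick subcategory they generate. Invertibility at $Y=X$ says that $X^\vee$ is a dual of $X$. It is compact because the unit is compact.

For a simple object $c$ and $j>0$,
$$\mathrm{Hom}(c,X^\vee[-j])=\mathrm{Hom}(c*X,\emptyset[-j])=0,$$
$$\mathrm{Hom}(X^\vee,c[-j])=\mathrm{Hom}(\emptyset,(X*c)[-j])=0.$$
Thus $X^\vee$ lies in the heart. The dual on the other side is obtained in the same way. This proves (1).

### The Grothendieck ring

The group $K_0(\mathcal A(\Sigma))=K_0(\mathcal T(\Sigma))$ is free over $\mathbb Z[A^{\pm1}]$ on the classes $[b(L)]$. Define a linear map from $\mathrm{Sk}(\Sigma)$ by $L\mapsto[L]$. By Theorem 6.1(b), it sends $B(L)$ to $[b(L)]$, so it is bijective.

The crossing complex has class $A[T_0]+A^{-1}[T_1]$. By (B2), a trivial circle has class $-A^2-A^{-2}$. Hence the map sends the skein class of every diagram to the class of the corresponding object. By Proposition 5.1, it is multiplicative. This proves (2) and (3).

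Finally, the equivalences of Lemma 4.3 are monoidal and preserve multicurves. They therefore preserve the objects $b(L)$ and the heart. A diffeomorphism identifies the construction for one handle decomposition with the construction for its image. This proves (4). ∎
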